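\documentclass[12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}\newcommand{\ee}{\mathbf e}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\rad}{\operatorname{rad}}\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

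\title{On the size of the Taylor coefficients of $L$-functions of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Taylor coefficients at $s=1$ of the $L$-series of all elliptic curves over $\BQ$, ordered by the naive height $H$. For every $m\ge1$ we prove, unconditionally, that the $m$-th coefficient is nonzero and has size $(\log H)^{m-1/2+o(1)}$ for a positive proportion of the curves. In particular, a positive proportion of all elliptic curves satisfy the analogue of the Brauer--Siegel theorem: the regulator times the analytic order of $\Sha$ is $H^{1/12+o(1)}$. The main tool is a moment estimate for partial sums of $1/L(E,s)$ which are longer than the square root of the conductor.
\end{abstract}

\section{Introduction}

An elliptic curve $E$ over $\BQ$ has a unique equation $y^2=x^3+ax+b$ with $a,b\in\BZ$ such that no prime satisfies $p^4\mid a$ and $p^6\mid b$. Its height is $H(E)=\max(4|a|^3,27b^2)$, and there are $\asymp X^{5/6}$ curves of height at most $X$. By the modularity theorem \cite{BCDT}, we may expand
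\[
L(E,s)=\sum_{m\ge r}c_m(E)(s-1)^m,\qquad c_r(E)\ne0 .
\]
Birch and Swinnerton-Dyer predict that $r$ is the rank of $E(\BQ)$ and that
\begin{equation}\label{BSD}
c_r(E)=\frac{\Omega_E\,\Reg(E)\,|\Sha(E)|\,\mathrm{Tam}(E)}{|E(\BQ)_{\rm tors}|^2}.
\end{equation}
We write $\Sha_{\rm an}(E)$ for the value of $|\Sha(E)|$ given by \eqref{BSD}, and $w(E)$ for the root number.

Much is known about the index $r$. Bhargava--Shankar \cite{BS} and Bhargava--Skinner \cite{BSk} showed that $r=0$ and $r=1$ each occur for a positive proportion of all curves. For quadratic twists, following the work of Smith \cite{Sm}, a proof of Goldfeld's conjecture has been announced in \cite{OA1}; see also Burungale--Tian \cite{BT}. These methods are $p$-adic. They say nothing about the higher coefficients, and the lower bound they give for $c_r$ is only of the order of the period, which is about $H^{-1/12}$.

The higher coefficients were studied by Wei--Zhai \cite{WZ}, who were motivated by the formulae of Yun--Zhang \cite{YZ} over function fields. They conjectured that $c_m\ne0$ for all $m\ge r$ in any family of quadratic twists. They proved this under GRH when the discriminant is large in terms of $m$. Unconditionally, using the method of Li \cite{Li}, they obtained $c_m\neq0$ for a proportion $\gg1/\log X$ of the twists.

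As for the size, the conjectures of Keating--Snaith \cite{KS} suggest that $|c_m|$ is typically $(\log H)^{m-1/2+o(1)}$. Radziwi\l\l--Soundararajan \cite{RS} proved this for $c_0$ and a positive proportion of quadratic twists under GRH. For the family of all curves, the analytic nonvanishing theorem of Young \cite{Y2} needs GRH and a hypothesis on root numbers. By \eqref{BSD}, the estimate $c_r=H^{o(1)}$ is the analogue of the Brauer--Siegel theorem proposed by Hindry \cite{Hi}. Over function fields it has been proved for special families \cite{HP,Gr}.

We prove the following results, with no unproved hypothesis.

\begin{theorem}\label{thm1}
Let $m\ge1$. There is a constant $C_m$ such that, for all large $X$, there are $\gg_m X^{5/6}$ elliptic curves $E/\BQ$ with $H(E)\le X$, $w(E)=-1$, $c_m(E)\neq0$ and
\[
\Bigl|\log|c_m(E)|-\bigl(m-\tfrac12\bigr)\log\log X\Bigr|\le C_m\sqrt{\log\log X}.
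\]
\end{theorem}

\begin{theorem}\label{thm2}
There is a set of elliptic curves over $\BQ$ of positive lower density, all of analytic rank one, along which
\[
\frac{\log\bigl(\Reg(E)\,\Sha_{\rm an}(E)\bigr)}{\log H(E)}\longrightarrow\frac1{12}.
\]
\end{theorem}

\begin{remark}
By Gross--Zagier and Kolyvagin, these curves have rank one and finite $\Sha$. A proof of \eqref{BSD} for all such curves is announced in \cite{OA2}. Granting it, $\Sha_{\rm an}(E)$ may be replaced by $|\Sha(E)|$ in Theorem \ref{thm2}. Our proofs use neither \cite{OA1} nor \cite{OA2}.
\end{remark}

\begin{remark}
We do not obtain the case $m=0$. The numerical inequality in \S\ref{s43} relies on the weight in the approximate functional equation vanishing at the square root of the conductor, and for $m=0$ it does not vanish there.
\end{remark}

The usual route to a positive proportion is a mollified second moment of $L$, which is not available for this family. We estimate a second moment of $1/L$ instead. As in the work of Hooley \cite{Ho2} and Wang \cite{Wa} on cubic forms, the coefficients of $1/L$ are essentially complete exponential sums, so one can apply Poisson summation to the modulus. We show that this turns the off-diagonal terms into a sum of Jacobi symbols over the solutions of $r^3+27m_1m_2=jc^2$. The trivial bound for that sum just reaches the square root of the conductor, and cancellation in the symbols takes us beyond it. A combinatorial identity then shows that the mollified values of $L$ are uniformly integrable, apart from the terms with two large prime factors. Those terms are too small to account for the first moment, and the theorem follows.

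Section 2 contains two exponential sum estimates. The second moment is treated in Section 3, and Theorems \ref{thm1} and \ref{thm2} are proved in Section 4.

\section{Preliminary results}

Let $X$ be large, and put
\[
A=X^{1/3},\quad B=X^{1/2},\quad \ell(n)=\frac{\log n}{\log X},\quad f(x)=x^3+ax+b,\quad \Delta=4a^3+27b^2 .
\]
Fix a smooth $W\ge0$ of integral $1$ with compact support in $(0,\infty)^2$, and set
\[
\E F=\frac1{AB}\sum_{a,b\in\BZ}W\Bigl(\frac aA,\frac bB\Bigr)F(a,b),\qquad \|F\|_\rho=(\E|F|^\rho)^{1/\rho}.
\]
We write $U\lesssim V$ for $U\ll X^\varepsilon V$, and we omit errors $O(X^{-100})$. The letters $C$ and $\eta$ denote large and small positive constants, which may change from line to line. For a smooth function $V$, we denote by $\|V\|$ its $C^k$-norm for a sufficiently large fixed $k$. Let $\ee_p$ be the character of $\BQ_p/\BZ_p$ such that $e(x)=\prod_p\ee_p(x)$ for $x\in\BQ$. Put $\epsilon_n=1$ or $i$ according as $n\equiv1$ or $3\pmod 4$.

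For $p\ge5$ let $\lambda(p)=-p^{-1/2}\sum_{x\bmod p}(f(x)/p)$, so that $|\lambda(p)|\le2$. Extend $\lambda$ multiplicatively to squarefree integers. For $(n,6)=1$ define the multiplicative function
\begin{equation}\label{Sdef}
S(n)=\frac1{n^2}\sideset{}{^*}\sum_{k\bmod n}\ \sum_{x,y\bmod n}e\Bigl(\frac{k(y^2-f(x))}n\Bigr)
=\frac{\epsilon_n}{n^{3/2}}\sideset{}{^*}\sum_{k\bmod n}\leg kn\sum_{x\bmod n}e\Bigl(-\frac{kf(x)}n\Bigr).
\end{equation}
For squarefree $n$ we have $S(n)=\mu(n)\lambda(n)n^{-1/2}$.

Let $\psi(a,b)=\sum_{u,v\bmod q}\hat\psi(u,v)e(-(ua+vb)/q)$ with $(q,n)=1$. Putting $h=kx$ in \eqref{Sdef} and applying Poisson summation, as in Young \cite{Y1}, we get
\begin{equation}\label{Poisson}
\E[\psi S(n)]=\frac{\epsilon_n}{n^{3/2}}\sum_{h,k\in\BZ}\hat\psi(h\bar n,k\bar n)\leg{qk}n e\Bigl(-\frac{h^3\overline{qk^2}}n\Bigr)\widehat W\Bigl(\frac{Ah}{qn},\frac{Bk}{qn}\Bigr).
\end{equation}

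We need four large sieve inequalities. The first three are classical (see \cite{IK}), and the last is Corollary 2 of Heath-Brown \cite{HB}.

\begin{lemma}\label{LS}
Let $a_n$ be supported on $1\le n\le N$, and let $K,T\ge1$. Then
\begin{gather*}
\sum_{\chi\bmod m}\int_{-T}^T\Bigl|\sum a_n\chi(n)n^{it}\Bigr|^2dt\ll(mT+N)\sum|a_n|^2,\\
\sum_{m\le K}\ \sum_{\chi\bmod m\ \mathrm{primitive}}\Bigl|\sum a_n\chi(n)\Bigr|^2\ll(K^2+N)\sum|a_n|^2,\\
\sum_{|h|\le T}\Bigl|\sum a_ne(h\theta_n)\Bigr|^2\ll(K+T)\sum|a_n|^2\quad\text{if the $\theta_n$ are $1/K$-spaced modulo $1$},\\
\sum_{r\le K}\mu^2(2r)\Bigl|\sum a_n\leg nr\Bigr|^2\ll(KN)^\varepsilon(K+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|.
\end{gather*}
\end{lemma}

The next lemma follows the method of Young \cite{Y1,Y2}, with mean value theorems in place of GRH. Compare Baier--Zhao \cite{BZ}.

\begin{lemma}\label{bilinear}
Let $|\psi|\le1$ have period $q$, where $24\mid q$. Let $\alpha,\alpha_1,\alpha_2$ be bounded by $1$ and supported on integers prime to $q$.
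\begin{enumerate}
\item[(1)] If $q^2N\le X^{2/3-\eta}$, then $\sum_{1<n\le N}\alpha(n)\E[\psi S(n)]\lesssim X^{-\eta/2}$.
\item[(2)] If $q$ is fixed, then $\sum\alpha_1(n_1)\alpha_2(n_2)\E[\psi S(n_1n_2)]\ll X^{-1/200}$, where the sum is over coprime $n_1,n_2\le X^{0.376}$ with $n_1n_2>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may suppose that $n\asymp N$. In (2) we put $n=n_1n_2$ and $\alpha=\alpha_1*\alpha_2$, and we restrict each $n_i$ to a dyadic interval and a class modulo $q$. We also remove the coprimality by M\"obius inversion. A common divisor $e$ gains a factor $1/e$ in each bound below, so we ignore it.

In \eqref{Poisson} only $|h|\lesssim qN/A$ and $0<|k|\lesssim K:=qN/B$ matter. The terms with $h=0$ give $\lesssim KN^{-1/2}$, which is acceptable. Fix $k$ and the class $u$ of $h\bar n$ modulo $q$. Put $m=qk^2$, write $h=\pm gh'$ with $g\mid m^\infty$ and $(h',m)=1$, and localize smoothly to $|h|\asymp H$. Put
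\[
m'=\frac m{(m,g^3)},\qquad T=1+\frac{H^3}{mN},\qquad Q=m'T\lesssim \frac{q^3N^2}X .
\]
By reciprocity the exponential is $e(h^3\bar n/m)\,e(-h^3/mn)$. Expand the first factor in characters $\chi$ modulo $m'$. Expand the second by Mellin inversion in $h^3/n$; the transform is $\ll T^{-1/2}$ and is concentrated on $|t|\lesssim T$. The condition $h\equiv un\pmod q$ is either empty or an average of characters $\chi_0(h'\bar n)$ modulo $q$. After separating the variables in $\widehat W$, we are left with
\begin{equation}\label{HA}
N^{-3/2}Q^{-1/2}\sum_{\chi\bmod m'}\int_{|t|\lesssim T}|\mathcal H\mathcal A|\,dt,\qquad
\mathcal A=\sum_n\alpha(n)\epsilon_n\hat\psi(u,k\bar n)\leg{qk}n\overline{\chi\chi_0}(n)n^{-it}.
\end{equation}
Here $\mathcal H$ is a smooth sum of $\chi^3\chi_0(h')h'^{3it}$ over $h'\asymp H/g$ prime to $m$.

By M\"obius inversion, $\mathcal H$ is a combination of $\lesssim1$ sums of length $Y\le H/g$ with a primitive character $\chi^*$ of conductor at most $qm'$. By the functional equation, each such sum is a polar term plus
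\begin{equation}\label{refl}
\lesssim Y^{1/2}\int_{|v|\lesssim1}\Bigl|\sum_{r\lesssim qQ/Y}\overline{\chi^*}(r)r^{-1/2-3it+iv}\Bigr|dv\lesssim(qQ)^{1/2}.
\end{equation}

We first treat \eqref{refl}. In (1) we may assume $K\gtrsim1$, so $q\le N$. Since $\sum|\hat\psi|^2\le1$,
\begin{equation}\label{psisum}
\sum_{u\bmod q}\Bigl(\sum_{n\asymp N}|\hat\psi(u,k\bar n)|^2\Bigr)^{1/2}\ll N^{1/2}(k,q)^{1/2}.
\end{equation}
Also $Q\lesssim N$. By Cauchy's inequality and Lemma \ref{LS}, the total is $\lesssim q^3N^{3/2}/X$, as required.

In (2), $\mathcal A$ is a product of two sums, of lengths $N_1$ and $N_2$. We apply H\"older's inequality with exponents $12,\frac{24}{11},\frac{24}{11}$. By Lemma \ref{LS}, the $L^{12}$-norm of \eqref{refl} is $\lesssim Y^{1/2}Q^{1/12}+Q^{1/2}$. By interpolation with the trivial bound, the other two norms are $\lesssim((Q+N_i)N_i)^{11/24}N_i^{1/12}$. Since $Q\lesssim X^{0.504}$ and $Y\lesssim\min(Q,X^{0.419})$, the total is
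\[
\lesssim B^{-1}N^{1/24}(Q+X^{0.376})^{11/12}(1+Y^{1/2}Q^{-5/12})\lesssim X^{-0.5+0.032+0.462}.
\]

A polar term is $O(H/g)$, and it occurs only when $\chi^3\chi_0$ is principal and $|t|\lesssim1$. There are $\lesssim1$ such $\chi$. We have
\[
Q^{-1/2}H/g\le N^{1/3}m^{1/3}g^{-1}m'^{-1/2}\le N^{1/3}\rho(k),
\]
where $\rho$ is multiplicative, $\rho(p)=p^{-1/3}$ and $\rho(p^2)=p^{-1/6}$ for $p\nmid q$, and $\rho(p^j)=1$ otherwise. In (1), by \eqref{psisum}, the polar terms give $\lesssim N^{-1/6}K^{2/3}=q^{2/3}N^{1/2}X^{-1/3}$.

In (2), write $k=k_1k_2$, where $k_1$ is the product of the primes $p\,\|\,k$ with $p\nmid q$. The $k_1$-part of $(qk/\cdot)\bar\chi$ is primitive modulo $k_1$, and $K^2\ll N$. The second inequality of Lemma \ref{LS} therefore bounds the polar terms by
\[
\lesssim N^{-1/6}\sum_{k_2}\rho(k_2)(K/|k_2|)^{1/6}\lesssim N^{-1/6}K^{5/12}\ll X^{-1/50}.\qedhere
\]
\end{proof}

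The following lemma is the source of the saving beyond the square root of the conductor. Its proof uses the classical correspondence between roots of quadratic congruences and binary forms, as in Hooley \cite{Ho1} and Duke--Friedlander--Iwaniec \cite{DFI}.

\begin{lemma}\label{divisor}
There are absolute constants $C,\eta>0$ with the following property. Let $Y\ge2$, and let $D\ge1$ and $j$ be integers with $D,|j|\le Y$. Let $\xi:\BZ^4\to\mathbb C$ be bounded by $1$ and have period $M\le Y$. Let $F$ be smooth and supported in $[-Y,Y]\times(0,Y]\times[-Y,Y]^2$, with derivatives of order $k$ being $O_k(Y^k)$. Then
\[
\sum_{\substack{Dr^3+27m_1m_2=jc^2\\ rm_1m_2\ne0}}\mu^2(2c)\leg rc\xi(r,c,m_1,m_2)F\Bigl(\frac rA,\frac cB,\frac{m_1}B,\frac{m_2}B\Bigr)\ll Y^CABX^{-\eta}.
\]
\end{lemma}

\begin{proof}
Each pair $(r,c)$ gives $\lesssim1$ solutions, so the trivial bound is $\lesssim Y^2AB$. We use the following principle repeatedly. Suppose that, for a parameter $Z$, some terms contribute $Y^CZ^{-\eta}$ times the trivial bound, and that the others can be treated with $(YZ)^C$ in place of $Y$. Taking $Z$ to be a small power of $X$, it is then enough to treat the others. We say that we \emph{discard} the former terms, and we keep the letter $Y$ for the enlarged parameter.

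\emph{Step 1.} Write $\mu^2(c)=\sum_{l^2\mid c}\mu(l)$, discard $l>Y$, and absorb $l^2\mid c$ in $\xi$. Write $r=r_0r_1$, where $r_1$ is the product of the primes $p\,\|\,r$ not dividing $6DM\max(1,|j|)$. Discard $|r_0|>Y$ and $r_1<A/Y$. By reciprocity, $(r/c)$ is $(c/r_1)$ times a periodic factor. If $j=0$, the P\'olya--Vinogradov inequality in $c$ finishes the proof.

If $j\ne0$, multiply the equation by $j$ and rename the variables. It remains to show that $\sum_r|\Sigma_r|\ll Y^CA^{5/2-\eta}$, where
\[
\Sigma_r=\sum_{c^2-m_1m_2=\alpha r^3}\leg cr\xi(c,m_1,m_2)F.
\]
Here $0\ne2\alpha\mid M$, and $r\in[A/Y,AY]$ is squarefree and lies in a fixed reduced class modulo $M$. If $|m_1|\le B/Z$, then $|c^2-\alpha r^3|\le XY/Z$. So we may smoothly discard $|m_1|\le B/Y$, and the weight becomes a smooth function $F_r(m_1,c)$.

\emph{Step 2.} Only the solutions with $(m_1,r)=1$ contribute. They are given by
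\[
m_1=m,\qquad c=ry-mx,\qquad m_2=r^2m'-2rxy+mx^2,
\]
where $x\in\BZ$ and $Q=\left(\begin{smallmatrix}m&y\\y&m'\end{smallmatrix}\right)$ is integral with $\det Q=-\alpha r$. The parameters are unique up to $(x,y)\mapsto(x+r,y+m)$. The matrix $Q$ has rank one modulo each $p\mid r$, so $(m/r)$ depends only on the $SL_2(\BZ)$-class of $Q$ when $(m,r)=1$. Call it $\chi(Q)$. Then $(c/r)=\chi(Q)(-x/r)$.

Remove the condition $(m,r)=1$ by M\"obius inversion. A divisor $d\mid(m,r)$ contributes $\lesssim Y^CB/d$ to $\Sigma_r$, because $y^2\equiv\alpha r\pmod m$ has $\lesssim Y^C$ solutions. So we discard $d>Y$. We now fix $d$, the class $x_0$ of $x$ modulo $M$, and the class of $Q$ modulo $dM$.

\emph{Step 3.} Let $G=SL_2(\BR)$, let $\Gamma=\Gamma(dM)$, and let $\Gamma_\infty$ be its lower unipotent subgroup. Let $J=\mathrm{diag}(1,-1)$ if $\alpha>0$, and $J=\pm I$ if $\alpha<0$. For $g\in G$ define $m,y$ by $\left(\begin{smallmatrix}m&y\\y&*\end{smallmatrix}\right)=\sqrt{|\alpha|r}\,gJg^T$, and put
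\[
\Psi_r(g)=\varphi(g)\sum_{x\equiv x_0\,(M)}\leg xrF_r(m,ry-mx),\qquad P_r(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Psi_r(\gamma g).
\]
Here $g_1$ is the first row of $g$, and $\varphi$ is a fixed smooth compactly supported function of $g_1/|g_1Jg_1^T|^{1/2}$ with $\int_{SO(J)}\varphi(gk)\,dk=1$. Each integral $Q$ of determinant $-\alpha r$ with the signature of $J$ corresponds to a coset $gSO(J)$. Let $\nu_r$ be the sum of the Haar measures on these cosets. By unfolding, our part of $\Sigma_r$ is at most $\int_{\Gamma\backslash G}|P_r|\,d\nu_r$.

On the support of $\Psi_r$ we have $|g_1|\le Y^C\sqrt A$. A unimodular lattice has $O(\rho^2)$ primitive vectors of length at most $\rho$ for $\rho\ge1$, so $P_r\ll Y^CA$ everywhere.

Let $t\le2$, and consider the set of $g\in\Gamma\backslash G$ for which $\BZ^2g$ has a nonzero vector of length at most $t$. By unfolding, its measure is $\lesssim Y^C$ times the number of pairs $(m,y\bmod m)$ with $0<|m|\le t^2\sqrt{|\alpha|r}$ and $y^2\equiv\alpha r\pmod m$. This is $\lesssim Y^Ct^2\sqrt A$. Thus the total mass of $\nu_r$ is $\lesssim Y^C\sqrt A$, and we may discard the cusps. We may therefore assume that the entries of $g$ are at most $Y$.

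\emph{Step 4.} Write $\gamma=\left(\begin{smallmatrix}u&v\\u'&v'\end{smallmatrix}\right)$, so that $|u|,|v|\le Y^C\sqrt A$. Smoothly discard $|u|\le\sqrt A/Y$. Let $m_0,y_0,m_0'$ be the entries attached to $g$. For $\gamma g$ we have
\[
m=m_0u^2+2y_0uv+m_0'v^2,\qquad ry-mx=m\Bigl(\frac{ru'}u-x\Bigr)+r\,\frac{y_0u+m_0'v}u .
\]
Hence the weight is a smooth function of $u/\sqrt A$, $v/\sqrt A$ and $ru'/u-x$. Its support and derivatives are bounded by powers of $Y$, uniformly in $r$ and $g$. Apply Poisson summation in $x$ modulo $rM$, and separate the variables by Fourier inversion. We find that $|P_r(g)|$ is at most $Y^C$ times an average, independent of $r$ and $g$, of sums
\[
A^{-1/2}\Bigl|\sum_{0<|h|\lesssim Y^CA}\leg hrb(h)\Bigr|,\qquad |b(h)|=\Bigl|\sum_\gamma\beta_\gamma e\Bigl(\frac{hu'}{Mu}\Bigr)\Bigr|,\quad|\beta_\gamma|\le1 .
\]
Distinct fractions $u'/Mu$ are $(Y^CA)^{-1}$-spaced modulo $1$, and each occurs at most $Y^C$ times. Lemma \ref{LS} gives $\sum|b(h)|^2\lesssim Y^CA^2$, and hence $\sum_{h_1h_2=\square}|b(h_1)b(h_2)|\lesssim Y^CA^{5/2}$. By Cauchy's inequality and the last part of Lemma \ref{LS}, the remaining terms contribute $\lesssim Y^CA^{9/4}$ to $\sum_r|\Sigma_r|$.
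\end{proof}

\section{A result on the second moment of the partial sums of $1/L$}

\begin{theorem}\label{thm3}
There is a multiplicative function $\varrho\ge0$ with $\sum_{j\ge1}\varrho(p^j)\ll1/p$ such that the following holds for every sufficiently small $\delta>0$. Let
\[
v(n)=\sum_{d\mid n,\ d\le X^\delta}\mu^2(d)V_d(\ell(n)),
\]
where $\|V_d\|\le1$ and $V_d(u)=0$ for $u\ge\frac12+2\delta$. Then, for every $r\ge1$,
\[
\Bigl\|\sum_{(n,6r)=1}\frac{\mu(n)\lambda(n)}{\sqrt n}v(n)\Bigr\|_{3/2}^2\ll2^{\omega(r)}\Bigl(\sum_n\varrho(n)|v(n)|^2+X^{-\delta}\Bigr).
\]
\end{theorem}

We wish to apply Poisson summation to both variables $n_1,n_2$ of the expanded square, so we cannot require them to be squarefree. We therefore replace $S(n_1)S(n_2)$ by a kernel which transforms well, and then add diagonal terms to make it positive.

\subsection{A positive kernel}

Let $p\ge5$. For $i,j\ge0$ and $e=i+j$, put $\cK^0_p(i,j)=S(p^e)+\Xi(i,j)$. Here $\Xi(i,j)=0$ if $ij=0$, and otherwise
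\begin{multline}\label{Xi}
\Xi(i,j)=\frac{\bar\epsilon_{p^e}}{p^{3e/2}}\sideset{}{^*}\sum_{k\bmod p^{e-1}}\leg kp^e\sum_{x\bmod p^{e-1}}\ee_p\Bigl(-\frac{kf(x)}{p^{e-1}}\Bigr)\\
\times\sum_{v_1,v_2\bmod p}\leg{v_1v_2}p\ee_p\Bigl(\frac{kv_1v_2(3x-p^{j-1}v_1-p^{i-1}v_2)}p\Bigr).
\end{multline}
The matrix $\cK_p^0$ is real and symmetric. The term $\Xi$ is chosen so that Lemma \ref{local}(1) below holds exactly.

Let $\beta=1$ if $p\mid f'(x)$ and $p^2\mid f(x)$ for some $x$, and $\beta=0$ otherwise. Let $\iota_\nu$ be the indicator of $p^{4\nu}\mid a$, $p^{6\nu}\mid b$. Let $\nu_j$ be the largest $\nu\le j/3$ with $\iota_\nu=1$.

\begin{lemma}\label{size}
We have $S(p^2)=\beta-\one_{p\mid\Delta}/p$ and $\Xi(1,1)\ll1/p$. For $i\le j$ and $j\ge2$,
\[
\cK_p^0(i,j)\ll j\,(\beta p^{\nu_j}+1/p)\,\one_{p^{\lfloor j/2\rfloor}\mid\Delta}.
\]
\end{lemma}

\begin{proof}
Let $e\ge2$. In \eqref{Sdef} with $n=p^e$, only those $x$ with $p^{\lfloor e/2\rfloor}\mid f'(x)$ contribute, and the sum over $k$ then forces $p^{e-1}\mid f(x)$. This gives the formula for $S(p^2)$. It also shows that, for $e\ge3$, $S(p^e)$ vanishes unless $\beta=1$ and $p^{\lfloor e/2\rfloor}\mid\Delta$. Next,
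\[
0\le\sum_{i\le e}S(p^i)=p^{-e}\#\{y^2\equiv f(x)\bmod p^e\}\le2\sum_{l\le e/2}p^l\operatorname{meas}\{x\in\BZ_p:p^{2l}\mid f(x)\}.
\]
The last set is a union of at most three balls $x_0+p^\rho\BZ_p$. For each ball, $p^{2l}$ divides all the coefficients of $f(x_0+p^\rho t)$. So $\nu=l-\rho$ is at most $l/3$. If $\nu>0$, then $p^{2\nu}\mid x_0$, $p^{4\nu}\mid f'(x_0)$ and $p^{6\nu}\mid f(x_0)$, whence $\iota_\nu=1$. Thus $S(p^{i+j})\ll jp^{\nu_j}$.

For $e\ge3$, the sum over $v_1,v_2$ in \eqref{Xi} is $(kx/p)$ times a constant of size $O(p^{3/2})$. So $x$ is a unit, and stationary phase leaves at most two points $x_0\in\BZ_p$ with $f'(x_0)=0$. The sum over $k$ becomes a Ramanujan sum, and $\Xi\ll\sum_{x_0}(\one_{p^{e-1}\mid f(x_0)}+p^{-1}\one_{p^{e-2}\mid f(x_0)})$. This is sufficient.

Finally, $p^2\,\Xi(1,1)$ is the sum of $(v_1v_2/p)$ over the zeros of $f(x)-v_1v_2(3x-v_1-v_2)$ modulo $p$. With $x_i=x-v_i$, this is the linear polynomial in $x$ which interpolates $f$ at $x_1,x_2$. For all but $O(p)$ pairs $(x_1,x_2)$ it has exactly one zero, and there $v_1/v_2=f(x_1)/f(x_2)$. It vanishes identically for only $O(1)$ pairs. Hence $p^2\,\Xi(1,1)=p\lambda(p)^2+O(p)$.
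\end{proof}

Let $C_0$ and $j_0$ be large absolute constants, and let $\Theta_j=\sum_{1\le\nu\le j/3}p^{2\nu}\iota_\nu$. Define $\cK_p=\cK_p^0+\mathrm{diag}(\mathcal D_j)$, where $\mathcal D_0=0$, $\mathcal D_1=C_0/p$ and
\[
\mathcal D_j=C_0j^6\bigl(S(p^2)+2/p+\Theta_j\bigr)\quad(2\le j<j_0),\qquad
\mathcal D_j=C_0j^6(1+\Theta_j)\one_{p^{\lfloor j/j_0\rfloor}\mid\Delta}\quad(j\ge j_0).
\]
Inequalities between matrices below refer to the associated Hermitian forms. Put $e_0=(1,0,0,\dots)^T$ and $\Phi_p=(1,S(p),0,\dots)^T$.

\begin{lemma}\label{psd}
Let $\mathbf d=\mathrm{diag}(1,\beta+C_0/p,\mathcal D_2,\mathcal D_3,\dots)$. Then $\cK_p\ge\frac12\mathbf d$, and in particular $e_0e_0^T\le2\cK_p$. Moreover $\Phi_p\Phi_p^T\le\varpi_p\cK_p$, where $\varpi_p=1$, $1+2/p$ or $4$ according as $p\nmid\Delta$, $p\,\|\,\Delta$ or $p^2\mid\Delta$.
\end{lemma}

\begin{proof}
We have $(\beta p^\nu+1/p)^2\le(\beta+1/p)(\beta p^{2\nu}+1/p)$. So, by Lemma \ref{size}, the entry $(i,j)$ of $\cK_p-\mathbf d$ is $\ll C_0^{-1/2}j^{-2}(\mathbf d_i\mathbf d_j)^{1/2}$ for $i\le j$, $j\ge1$. The entry $(0,0)$ is zero. Taking the Hilbert--Schmidt norm gives the first claim.

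It follows that $\Phi_p\Phi_p^T\le2\mathbf d\le4\cK_p$ in all cases. If $p\nmid\Delta$, then $\cK_p-\Phi_p\Phi_p^T$ is diagonal and nonnegative. If $p\,\|\,\Delta$, its zeroth row is $(0,0,-1/p,0,\dots)$, and the remaining block is at least the corresponding block of $\frac14\mathbf d$. Hence it is at least $-e_0e_0^T/p\ge-(2/p)\cK_p$.
\end{proof}

\subsection{The contribution of the off-diagonal terms}

Let $\psi$ be bounded by $1$ with period $q\le X^{1/10}$, where $24\mid q$. Let $t,d_1,d_2$ be squarefree and prime to $q$. Define $\cK^0_t(n_1,n_2)$ as a product over primes. With $p^i\,\|\,n_1$ and $p^j\,\|\,n_2$, the local factor is $\cK_p^0(i,j)$ if $p\nmid t$, and $S(p^{i+j+2})$ if $p\mid t$. For $V$ supported in $[1,2]^2$ with $\|V\|\le1$, put
\[
\mathcal T=\sum_{\substack{d_1\mid n_1,\ d_2\mid n_2\\(n_1n_2,q)=1,\ tn_1n_2>1}}V\Bigl(\frac{n_1}{N_1},\frac{n_2}{N_2}\Bigr)\E[\psi\,\cK^0_t(n_1,n_2)],\qquad N=t^2N_1N_2,\quad x=\frac NX.
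\]

\begin{proposition}\label{offdiag}
Suppose that $0<\delta\le10^{-3}$, $N_1,N_2\le X^{1/2+2\delta}$ and $x\le X^{4\delta}$. Then, with absolute constants $C,\eta>0$,
\begin{align}
\mathcal T&\lesssim q^C\bigl\{x^{1/2}(t^{-2}+x+X^{-1/3})+X^{-1/25}t^{-2}\bigr\},\label{T1}\\
\mathcal T&\ll(qtd_1d_2X^\delta)^CX^{-\eta}.\label{T2}
\end{align}
\end{proposition}

We begin by transforming $\mathcal T$. Put $n=t^2n_1n_2$ and apply Poisson summation as in \eqref{Poisson}, regarding $\psi$ as a function modulo $q^2$. Then $q\mid k$. We put $c=qk$, so that $q^2\mid c$.

For $p^e\,\|\,n$, the local Fourier coefficient is taken at $(h,k)\overline{q^2n/p^e}$. If $p\nmid k$, it equals
\[
\epsilon_{p^e}p^{-3e/2}\leg{n/p^e}{p^e}(n,k)_p\,\ee_p\Bigl(-\frac{h^3}{c^2n}\Bigr),
\]
where $(n,k)_p$ is the Hilbert symbol. If $p\,\|\,k$, $p\nmid t$ and $p\mid(h,n_1,n_2)$, it is the same expression multiplied by
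\begin{equation}\label{kappa}
\kappa_p=\sum_{\substack{v_1,v_2\bmod p\\v_1n_2\equiv v_2n_1\equiv h\ (p)}}\leg{Dv_1v_2}p\ee_p\Bigl(\frac{v_1v_2(3h-v_1n_2-v_2n_1)}{Dc^2}\Bigr),
\end{equation}
with $D=t^2$. To see this, multiply $v_1$ by $p^{1-j}n_2/k$ and $v_2$ by $p^{1-i}n_1/k$ in \eqref{Xi}. In all other cases with $p\mid(n,k)$ the coefficient vanishes, and we put $\kappa_p=0$. For $p\mid c$ and $p\nmid n$, put $\kappa_p=(n,k)_p\ee_p(h^3/c^2n)$. By the product formulae for $\ee_p$, for the Hilbert symbol and for Gauss sums, when $n>1$ we have
\[
\E[\psi\,\cK_t^0(n_1,n_2)]=\frac{\epsilon_n}{n^{3/2}}\sum_{h}\sum_{k\ne0}\hat\psi(h\bar n,k\bar n)\,e\Bigl(-\frac{h^3}{c^2n}\Bigr)\widehat W\Bigl(\frac{Ah}{q^2n},\frac{Bk}{q^2n}\Bigr)\prod_{p\mid c}\kappa_p .
\]
For $n=1$ the right side is negligible, so we may include that term.

At the cost of a factor $q^C$, fix the arguments of $\hat\psi$. Absorb the resulting congruences modulo $q^2$, and $\epsilon_n$, in the $\kappa_p$ with $p\mid q$. Absorb the conditions $(d_i,c)\mid n_i$ in the $\kappa_p$ as well. Put $d_i'=d_i/(d_i,c)$ and replace $n_i$ by $d_i'n_i$. Then $n=Dn_1n_2$ with $D=t^2d_1'd_2'$, we may assume $(D,c)=1$, and \eqref{kappa} keeps its form.

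Let $c_p$ and $q_p$ be the $p$-parts of $c$ and $q$. As a function of $(h,n_1,n_2)$, $\kappa_p$ has period $c_p^2$. Put
\[
\hat\kappa_p=c_p^2\int_{\BZ_p^3}\kappa_p\,\ee_p\Bigl(\frac{rh+m_1n_1+m_2n_2}{c^2}\Bigr)dh\,dn_1dn_2,\qquad\cN=Dr^3+27m_1m_2 .
\]

\begin{lemma}\label{local}
\begin{enumerate}
\item[(1)] If $p\,\|\,c$ and $p\nmid rd_1d_2$, then $\hat\kappa_p=(-3r/p)\one_{p^2\mid\cN}$.
\item[(2)] If $p\,\|\,c$, then $|\hat\kappa_p|\le\one_{p^2\mid\cN}+p^{-1}\one_{p\mid\cN}$. If also $p\mid r$, then $\hat\kappa_p=0$ unless $p\mid(m_1,m_2)$.
\item[(3)] If $p^2\mid c$ and $p\nmid q$, then $\hat\kappa_p\ll c_p^{1/4}(r,c_p^2)\bigl(\one_{c_p^2\mid\cN}+p^{-1}\one_{c_p^2\mid p\cN}\bigr)$.
\item[(4)] If $p\mid q$, then $\hat\kappa_p\ll c_p^{2/3}(r,c_p)\one_{c_p^2\mid q^2\cN}$.
\item[(5)] If $p^2\mid c$ and $r=0$, then $\hat\kappa_p\ll c_p^{3/2}$, and $\hat\kappa_p=0$ unless $(m_i,c_p^2)\gg c_p^{3/2}q_p^{-2}$ for $i=1,2$.
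\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\,\|\,c$ and $p\nmid d_1d_2$. Formula \eqref{kappa} gives $\kappa_p$ everywhere except on the set where $p\mid h$ and $p\nmid n$. On that set $\kappa_p=(n/p)$. The transform of this piece is bounded by $1$ and supported on $p\mid(r,m_1,m_2)$.

For fixed $v_1,v_2$, the summand of \eqref{kappa} is a character of the lattice $\BZ_p(v_1v_2,v_1,v_2)+p\BZ_p^3$, which has index $p^2$. Its transform is $(Dv_1v_2/p)$ if the vector
\[
\mathbf z=(r,m_1,m_2)-D^{-1}(-3v_1v_2,\ v_1v_2^2,\ v_1^2v_2)
\]
satisfies $p\mid\mathbf z$ and $p^2\mid\mathbf z\cdot(v_1v_2,v_1,v_2)$, and it is zero otherwise. The first condition is soluble in units $v_1,v_2$ exactly when $p\nmid r$ and $p\mid\cN$, and the solution is then unique. Given this, $D\cN\equiv27v_1v_2\,\mathbf z\cdot(v_1v_2,v_1,v_2)\pmod{p^2}$. This proves (1). If $p\mid d_1d_2$, the lattice is replaced by $p\BZ_p^3$, and we get $p^{-1}(-3r/p)\one_{p\mid\cN}$. This proves (2).

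Now let $p^2\mid c$, so that $n_1,n_2$ are units. Put $y=h^3/Dn_1n_2$ and $\Phi=y+rh+m_1n_1+m_2n_2$. On linearizing modulo $c_p$, we see that $c_p\hat\kappa_p$ is a sum of $\ee_p(\Phi/c^2)$, with weights bounded by $1$, over the critical points modulo $c_p$. These are the solutions of
\[
3h^2\equiv-rDn_1n_2,\qquad m_1n_1\equiv m_2n_2\equiv y\pmod{c_p}.
\]
At a critical point, expansion gives $c_p\mid\Phi$ and $n_1n_2\cN\equiv27y\Phi\pmod{c_p^2}$. Note that $\Phi$ is homogeneous of degree one.

If $p\mid q$, scaling by $1+q^2\BZ_p$ shows that only points with $c_p^2\mid q^2\Phi$ contribute. Put $g=(r,c_p)$. Given $n_1$, there are $\ll\min(g^{3/2},c_p)$ choices for $n_2$, and then $\ll g^{1/2}$ choices for $h$. This proves (4).

If $p\nmid q$, scaling by all units produces a Ramanujan sum modulo $c_p$ with argument $\Phi/c_p$. For $p\nmid r$ there is at most one critical point up to scaling, and (3) follows. For $p\mid r$ we have $p\mid y$, so $\hat\kappa_p=0$ unless $c_p^2\mid\cN$. To bound its size, split according to $p^\alpha\,\|\,h$ and put $P=c_p^2p^{-3\alpha}$. If $P>1$, this piece of $\hat\kappa_p$ is supported on $p^{2\alpha}\mid r$. The integral over $n_1,n_2$ is $\ll1/P$ by stationary phase if $P\ge p^2$, and it is $\ll p^{-1/2}$ by Weil's bound if $P=p$. So the piece is $\ll p^{2\alpha+1/2}$. The pieces with $P\le1$ together cover $h\in p^{\alpha_0}\BZ_p$, say. Their sum is at most $c_p^2p^{-\alpha_0}$, and it vanishes unless this number divides $r$. This proves (3).

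If $r=0$, only those $h$ with $c_p\mid3h^2$ contribute. They have measure $\ll c_p^{-1/2}$, and for them $\kappa_p$ has a period $\ll q_p^2c_p^{1/2}$ in each $n_i$. This proves (5).
\end{proof}

\begin{proof}[Proof of Proposition \ref{offdiag}]
Localize smoothly to $|c|\asymp K$, where $K\lesssim q^3N/B$. Split the sum over $h$ smoothly into the range $|h|\ll(NK^2)^{1/3}$ and dyadic ranges $|h|\asymp H$ above it. Write $H^3=TNK^2$, so that $T\ge1$ and $H\lesssim q^2N/A$. Poisson summation in $h,n_1,n_2$ modulo $c^2$ gives
\begin{equation}\label{dual}
N^{-3/2}\sum_c c^{-2}\sum_{r,m_1,m_2}I\prod_{p\mid c}\hat\kappa_p,\qquad I=\int F(h,n_1,n_2)\,e(-\Phi/c^2)\,dh\,dn_1dn_2 .
\end{equation}
Here $\Phi$ is as above, and $F$ is a bounded weight which is smooth at the scales $H$ and $N_i/d_i'$.

Put $R=TK^2/H$ and $J=DTK^2/N$, so that $J\lesssim q^6Dx$. We claim that $I\lesssim HN/DT$, and that $I$ is negligible unless
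\[
|r|\lesssim R,\qquad|m_i|\lesssim TK^2d_i'/N_i,\qquad|\cN|\lesssim JK^2 .
\]
For $T\lesssim1$ this follows by integration by parts. For larger $T$, apply stationary phase in $n_1,n_2$, uniformly in $h$ (see \cite{KPY}). It gains a factor $1/T$ and replaces $\Phi$ by $h(r+3(m_1m_2/D)^{1/3})$. The integral over $h$ then forces $|r+3(m_1m_2/D)^{1/3}|\lesssim R/T$, and so $|\cN|\lesssim DR^3/T=JK^2$. This proves the claim. Let $c_0$ denote the squarefull part of $c$.

\emph{The terms with $m_1m_2=0$.} They are negligible unless $T\lesssim1$. The terms with $m_1=0$ sum back to the original expression, with $\prod\kappa_p$ replaced by its mean over $n_1$. This mean vanishes if $p\,\|\,c$ for some $p$. For $p\mid q$ it vanishes unless $c_p^2\mid q^2h^3$. For the other $p$ it is a normalized Gauss or Ramanujan sum, which vanishes unless $c_p^2\mid ph^3$. Its average size over $h\neq0$ is then $\ll c_p^{-2/3}$; this improves to $O(p^{-2})$ if $c_p=p^2$, and to $0$ if $c_p=p^3$. The terms with $m_2=0$, or with $m_1=m_2=0$, are bounded in the same way. Treating $h=0$ separately, we obtain
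\[
\lesssim q^Ct^{-2}\bigl(N^{-1/6}K^{1/4}+N^{-1/2}K^{1/2}\bigr)\ll q^Ct^{-2}X^{-1/25}.
\]

\emph{The terms with $r=0$ and $m_1m_2\ne0$.} By Lemma \ref{local}(2) and (5), for each $c$ there are $\lesssim q^CJ/c_0$ pairs $(m_1,m_2)$, each of weight $\lesssim c_0^{3/2}$. Since $\sum_cc_0^{1/2}\lesssim K$, they contribute $\lesssim q^CN^{-3/2}HK\lesssim q^Cx^{1/2}X^{-1/3}$.

\emph{The terms with $rm_1m_2\ne0$.} Each triple $(c,r,\cN)$ gives $\lesssim1$ pairs $(m_1,m_2)$. By Lemma \ref{local}, for each $c$,
\[
\sum_{r,m_1,m_2}\prod_{p\mid c}|\hat\kappa_p|\lesssim q^CR(1+J)\prod_{p\mid q}c_p^{2/3}\prod_{p\nmid q,\ p^2\mid c}c_p^{1/4}.
\]
So these terms contribute $\lesssim q^CKN^{-1/2}(t^{-2}+x)$ to \eqref{dual}. This proves \eqref{T1}.

For \eqref{T2}, put $Y=qtd_1d_2X^\delta$; only the last group of terms needs further work. The count just made gains a power of $Z$ if $K<B/Z$, if $c_0>Z$, or if $(r,c/c_0)>Z$. We discard these terms, in the sense of the proof of Lemma \ref{divisor}. Then $K,N_1,N_2$ are within a factor $Y^C$ of $B$, $R$ is within a factor $Y^C$ of $A$, and $T,J\le Y^C$.

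Write $c=\pm c_0c_1c_2$ with $c_1=(c/c_0,rd_1d_2)$, and fix $c_0,c_1\le Y^C$. The product of the $\hat\kappa_p$ over $p\mid c_0c_1$ is at most $Y^C$, and it is periodic in $(r,c_2,m_1,m_2)$ with period at most $Y^C$. By Lemma \ref{local}(1), the product over $p\mid c_2$ is $(-3r/c_2)\one_{c_2^2\mid\cN}$. Thus $\cN=jc_2^2$ with $|j|\le Y^C$. Finally, $N^{-3/2}c^{-2}I$ is $Y^C/AB$ times a weight of the kind allowed in Lemma \ref{divisor}. That lemma gives \eqref{T2}.
\end{proof}

\subsection{The proof of Theorem \ref{thm3}}

Let $\cK=\bigotimes_{p\ge5}\cK_p$, and put
\[
\cQ(v)=\sum_{(n_1n_2,6)=1}\cK(n_1,n_2)v(n_1)\overline{v(n_2)}\ge0 .
\]
By Lemma \ref{psd}, the squared modulus of the sum in the theorem is at most $2^{\omega(r)}\varpi\cQ(v)$, where $\varpi=\prod\varpi_p$.

We have $\E\varpi^3\ll1$. Indeed, $\prod_{p\mid\Delta}(1+2/p)^6\ll\sum_{d\mid\Delta}C^{\omega(d)}/d$ and $\prod_{p^2\mid\Delta}4^6\ll\sum_{d^2\mid\Delta}C^{\omega(d)}$, where both sums are over squarefree $d\ll X^{1/20}$. For the second bound, take $d$ to be the product of the smallest tenth of the primes in question. Both sums have bounded mean. By H\"older's inequality it is now enough to prove
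\begin{equation}\label{Qbound}
\E\cQ(v)\ll\sum_n\varrho(n)|v(n)|^2+X^{-\delta}.
\end{equation}

Expand $\cK$ by choosing at each prime either $\cK_p^0$ or one summand of some $\mathcal D_j$. Let $g$ be the product of the $p^j$ for which the second choice is made. Write $g=g_1g_2g_3g_4$ according as the summand is a multiple of $1/p$, a multiple of $S(p^2)$, a multiple of $\one_{p^{\lfloor j/j_0\rfloor}\mid\Delta}$ alone, or contains a factor $p^{2\nu}\iota_\nu$. Put $t=\rad(g_2)$ and $u=\prod_{p\mid g_4}p^\nu$. Then $t^2\mid g$ and $u^3\mid g_4\mid u^\infty$.

\emph{The terms with $u\le X^{4\delta}$.} Replace $n_i$ by $gn_i$, and remove the condition $(n_i,g_1g_2)=1$ by M\"obius inversion. Each term becomes a combination of $\lesssim X^{2\delta}$ sums $\mathcal T$, together with the part where $t=n_1=n_2=1$. The coefficients are $\lesssim u^2/\rad(g_1)$, and
\[
q\le24u^6(g_3g_4)^{1/j_0},\qquad x\le X^{4\delta}t^2/g^2 .
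\]
The condition $p^l\mid\Delta$ has density $\ll p^{-\max(1,l/2)}$, and $\iota_\nu$ has mean $p^{-10\nu}$. So the parts with $t=n_1=n_2=1$ total $\ll\sum\varrho(g)|v(g)|^2$, for a function $\varrho$ as in the theorem.

By \eqref{T1} we have $\mathcal T\lesssim q^C(X^{6\delta}(gt)^{-1}+X^{-1/25}t^{-1})$. If $j_0$ is large enough in terms of $C$, the sums $\mathcal T$ with $g>G$ therefore contribute $\lesssim X^{C\delta}(G^{-1/4}+X^{-1/50})$. By \eqref{T2}, those with $g\le G$ contribute $\ll(GX^\delta)^CX^{-\eta}$. Take $G$ to be a small power of $X$, and then $\delta$ small. Both contributions are $O(X^{-\delta})$.

\emph{The terms with $u>X^{4\delta}$.} These come from non-minimal equations, and we use induction on the height. Let $\mathcal M(X)$ be the supremum of $\E\cQ(V(\cdot/N))$ over $N\le X^{1/2+2\delta}$ and over $V$ supported in $[1,2]$ with $\|V\|\le1$. Since $e_0e_0^T\le2\cK_p$, multiplying a function by $\one_{(n,d)=1}$, or by $\one_{d\mid n}$ with $d$ squarefree, increases $\cQ$ by at most a factor $C^{\omega(d)}$.

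Let $\cK'_p$ be $\cK_p$ without the terms containing $\Theta_j$. By Lemma \ref{psd}, $-\cK_p\le\cK_p'\le\cK_p$. So the terms with given $u$ and $g_4$ contribute
\[
\lesssim u^2\,\E\bigl[\one_{u^4\mid a,\,u^6\mid b}\ \cQ\bigl(v(g_4\,\cdot)\one_{(\cdot,u)=1}\bigr)\bigr].
\]
Let $w$ be a power of $2$ with $u^{3/5}\le w<2u^{3/5}$. For $p\nmid6u$, the kernel $\cK_p$ is unchanged when $(u^4a',u^6b')$ is replaced by $(w^4a',w^6b')$. This substitution carries the weight for $X$ to the weight for $X'=X(w/u)^{12}<X$. We have $X^{1/2+2\delta}/g_4\le X'^{1/2+2\delta}$. Hence the last display is $\lesssim u^2(w/u)^{10}X^{2\delta}\mathcal M(X')$, and the total is $\lesssim X^{-2\delta}\sup_{X'<X}\mathcal M(X')$.

Both estimates apply also to $v=V(\cdot/N)$. They give $\mathcal M(X)\lesssim1+X^{-2\delta}\sup_{X'<X}\mathcal M(X')$, and hence $\mathcal M(X)\lesssim1$. This proves \eqref{Qbound} and Theorem \ref{thm3}.\qed

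\section{The proofs of Theorem 1.1 and Theorem 1.2}

Fix $\delta\le10^{-5}$ as in Theorem \ref{thm3}. We shall choose a small constant $\epsilon\le\delta$, then a large constant $z$, and finally let $X\to\infty$. Implied constants may depend on $m$, $\epsilon$ and $z$ unless we say otherwise.

\subsection{The family and its Dirichlet polynomials}

Let $\E_0$ be $\E$ conditioned on
\[
a\equiv0\ (16),\quad b\equiv16\ (64),\quad a\equiv1\ (3),\quad(a,b)\equiv(0,1)\ (p)\ \text{ for }5\le p\le z .
\]
These curves have good reduction at all $p\le z$. If $\Delta/2^8$ is squarefree, it is the conductor $N_E$.

For each $a$ with $p\nmid a$ there are $\ll B/p^2+1$ values of $b$ with $p^2\mid\Delta$. If $p\mid(a,\Delta)$, then $p\mid b$. Summing over $p\ll B$, we see that the pairs with $p^2\mid\Delta$ for some $p>\log X$ have measure $o(1)$. It follows that $\Delta/2^8$ is squarefree outside a set of measure at most $C/z+o(1)$, with $C$ absolute. It also follows that $N_E\ge X/\log X$ outside a set of measure $o(1)$.

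To control the root number we average over a fixed set of twists. This extends the use of the twist by $-1$ in Wong \cite{Wo} and Bhargava--Shankar \cite{BS}. Let $\mathscr D$ be the set of products of distinct primes $l\le z$ with $l\equiv5\pmod{12}$, and put
\[
\E^*F=\frac1{|\mathscr D|}\sum_{d\in\mathscr D}\E_0F(d^2a,d^3b).
\]
From now on, norms and measures refer to $\E^*$. If $\Delta/2^8$ is squarefree, then $\chi_l(-N_E)=(3/l)=-1$, and so
\begin{equation}\label{root}
w(E^{(d)})=\mu(d)w(E)\qquad(d\in\mathscr D).
\end{equation}

For $y\le\infty$ define the Dirichlet series
\[
L_y=\prod_{z<p\le y}\Bigl(1-\frac{\lambda(p)}{p^s}+\frac{\one_{p\nmid\Delta}}{p^{2s}}\Bigr)^{-1},\qquad L=L_\infty,\qquad\cE=L_{X^{3/16}},\qquad g=\sum_{p>X^{3/16}}\frac{\lambda(p)}{p^s}.
\]
We write $F(n)$ for the coefficients of a Dirichlet series $F$. For $V$ smooth and compactly supported on $[0,\infty)^k$, put
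\[
[F_1,\dots,F_k;V]=\sum_{n_1,\dots,n_k}\frac{F_1(n_1)\cdots F_k(n_k)}{\sqrt{n_1\cdots n_k}}V(\ell(n_1),\dots,\ell(n_k)).
\]
Its \emph{length} is the maximum of $u_1+\dots+u_k$ on the support of $V$. We call it \emph{balanced} if $F_i=L_{y_i}^{e_i}$ with $e_i=\pm1$ and $\sum e_i=0$. In that case we put $y=\min(X,y_1,\dots,y_k)$ and $\mathcal R=(\log X/\log y)^C$. Until \S\ref{s44} we shall have $\mathcal R\ll1$.

\begin{lemma}\label{balanced}
Let $Z$ be a balanced sum with weight $V$.
\begin{enumerate}
\item[(1)] If $j\ge1$ and $Z$ has length at most $0.376/j$, then $\|Z\|_{2j}\ll\mathcal R\|V\|$.
\item[(2)] If $Z=[L_y,L^{-1};V]$ with $V$ supported in $u_1\le\delta$, $u_2\le\frac12+\delta$, then $\|Z\|_{3/2}\ll\mathcal R\|V\|$.
\item[(3)] If $Z$ has length at most $0.376$ and all $y_i=\infty$, then $\E^*[w(E)Z]\ll(|\mathscr D|^{-1/2}+z^{-1/2})\|V\|$.
\end{enumerate}
For large $X$, the constants in (1) and (3) do not depend on $z$.
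\end{lemma}

\begin{proof}
(1) Since $Z^j$ is balanced, we may take $j=1$. By Fourier inversion,
\[
Z=\int\hat V(\tau)\sum_{n\le X^{0.376}}\frac{c_\tau(n)}{\sqrt n}\,d\tau
\]
with $c_\tau$ multiplicative. Put $\theta_p=\min(1,(1+|\tau|)\ell(p))$ for $p\le y$, and $\theta_p=1$ for $p>y$. For $p\le y$ the Euler factor is $1$ at $\tau=0$. Hence $c_\tau(p^i)\ll i^C\theta_p$, and $c_\tau(p)=\alpha(p)\lambda(p)$ with $\alpha(p)\ll\theta_p$ independent of the curve. Moreover
\begin{equation}\label{theta}
\exp\Bigl(C\sum_{p\le X}\theta_p/p\Bigr)\ll(1+|\tau|)^C\mathcal R .
\end{equation}
Write $n=rn_0$, with $r$ squarefull, $n_0$ squarefree and $(r,n_0)=1$, and use the triangle inequality in $r$. At each prime we have $\left(\begin{smallmatrix}1&\lambda\\\lambda&\lambda^2\end{smallmatrix}\right)\le\left(\begin{smallmatrix}1&\lambda\\\lambda&4\end{smallmatrix}\right)$. So, for any set of such $n_0\le X^{0.376}$, Lemma \ref{bilinear}(2) gives
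\begin{equation}\label{sieve}
\E_0\Bigl|\sum_{n_0}\frac{\alpha(n_0)\lambda(n_0)}{\sqrt{n_0}}\Bigr|^2\le\sum_{n_0}\frac{4^{\omega(n_0)}|\alpha(n_0)|^2}{n_0}+O(X^{-1/300}).
\end{equation}
Twisting by $d$ only multiplies $c_\tau(n)$ by $\chi_d(n)$. Now (1) follows from \eqref{theta}.

(2) Put $\tau=\tau_1-\tau_2$. In this case
\[
c_{\tau_1,\tau_2}(p^j)=e^{-i\tau_2\ell(p^j)}\sum_{1\le k\le j}L_y(p^k)L^{-1}(p^{j-k})\bigl(e^{-i\tau\ell(p^k)}-1\bigr)\qquad(p\le y).
\]
For $p>y$ we keep the usual convolution formula. Expand these formulae at the primes dividing $r$. Then $Z$ is a sum over $r=r_1r_2$ of $L_y(r_1)L^{-1}(r_2)r^{-1/2}$ times a sum of the shape in Theorem \ref{thm3}. Its weight $v$ does not depend on the curve, has $\|V_d\|\le2^{\omega(r)}\|V\|$, and satisfies
\[
|v(n)|\le\int|\hat V|\prod_{p^j\|r}Cj\theta_p\prod_{p\mid n}C\theta_p\ d\tau_1d\tau_2 .
\]
The measure $\E^*$ is dominated by a constant times $\E$, formed with a different $W$. So (2) follows from Theorem \ref{thm3}, Minkowski's inequality and \eqref{theta}.

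(3) By (1), the twists of the curves with $\Delta/2^8$ not squarefree contribute $\ll z^{-1/2}\|V\|$. For the other curves, by \eqref{root}, averaging over $d$ restricts $n$ by the conditions $(n/l)=-1$ for all our primes $l$. The terms in which $r$ is not a square contribute $o(\|V\|)$, since $\sum\ell(p)p^{-3/2}=o(1)$. If $r$ is a square, then $n_0>1$. Once the other prime factors of $n_0$ are fixed, its largest one lies in a set of residue classes of density $1/|\mathscr D|$. Over this set, $\sum_{p\le X}\theta_p/p\ll(1+|\tau|)/|\mathscr D|$. So \eqref{sieve} gains a factor $1/|\mathscr D|$.
\end{proof}

\subsection{Uniform integrability}

Up to $n=X^{9/16}$, the series $L/\cE+\cE/L$ and $2+g^2$ have the same coefficients. In this range we therefore have
\begin{equation}\label{identity}
L=L^\flat+\cE g^2,\qquad L^\flat=2\cE-\cE^2L^{-1}.
\end{equation}

\begin{proposition}\label{UI}
Let $\Omega=PM^2$, where $P=[L_y;\cdot\,]$ and $M=[L_y^{-1};\cdot\,]$ have fixed weights and lengths at most $1/64$ and $\delta$ respectively. If $V$ is supported in $u\le\frac12+\frac34\delta$, then
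\[
\|\Omega\,[L^\flat;V]\|_{24/23}\ll\mathcal R\|V\|.
\]
\end{proposition}

\begin{proof}
Let $F,H$ be Dirichlet series with $F(1)=1$. Put $F_\sigma(n)=F(n)e^{-\sigma\ell(n)}$ and $\Lambda(n)=\ell(n)(\log F)(n)$. Let $\phi$ be smooth, with $\phi(u)=1$ for $u\le\alpha$ and $\phi(u)=0$ for $u\ge\alpha'$, where $\alpha>0$. Differentiate $[F_\sigma,FF_\sigma^{-1}H;\phi(u_1)V(u_1+u_2)]$ in $\sigma$ and integrate from $0$ to $\infty$. This gives
\begin{multline}\label{factor}
[FH;V]=[F,H;\phi(u_1)V(u_1+u_2)]\\
+\int_0^\infty\bigl[\Lambda,F,FF_\sigma^{-1}H;\ e^{-\sigma(u_0+u_1)}(\phi(u_1)-\phi(u_0+u_1))V(u_0+u_1+u_2)\bigr]d\sigma .
\end{multline}
The last weight is supported in $u_1\le\alpha'$, $u_0+u_1\ge\alpha$, so its norm decays exponentially in $\sigma$. We separate the variables by Fourier inversion, increasing each length by at most $\delta/4$. The factor $e^{-\sigma\ell(n)}$ in $F_\sigma^{-1}$ is regarded as part of a weight. These operations cost only powers of $1+\sigma$.

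First apply \eqref{factor} to $P$, with $F=L_y$, $H=1$, $\alpha=\delta/4$ and $\alpha'=\delta/2$. Since $\Lambda=(\ell F)\cdot F^{-1}$, this writes $P$ as a superposition of products $YP'$. Here $Y=[L_y;\cdot\,]$ has length at most $\delta$, and $P'$ is balanced of length at most $1/64+\delta$. By Lemma \ref{balanced}(1), $P'$ and $YM$ are bounded in $L^{48}$.

Next apply \eqref{factor} with $(F,H)=(\cE,1)$ and $(\cE^2,L^{-1})$, taking $\alpha=0.1245$ and $\alpha'=0.125$. Then $\Omega[L^\flat;V]$ is a superposition of $P'$ times products of four types:
\begin{gather*}
([\cE]M)\,(YM),\qquad[\Lambda]\,([\cE]M)\,[\cE\cE_\sigma^{-1}]\,(YM),\\
([\cE^2]M^2)\,([L^{-1}]Y),\qquad[\Lambda]\,([\cE^2]M^2)\,([\cE^2\cE_\sigma^{-2}L^{-1}]Y).
\end{gather*}
Every factor shown is balanced. The factors $[\cE^i]M^i$ have length less than $0.376/3$, so they are bounded in $L^6$. The factors containing $\cE_\sigma$ have length at most $0.3755+2\delta$, so they are bounded in $L^2$. In $[\Lambda]$, the terms with $n>X^{3/16}$ are proper prime powers and contribute $O(1)$; the rest is bounded in $L^4$. Finally, $[L^{-1}]Y$ is bounded in $L^{3/2}$ by Lemma \ref{balanced}(2). Since $\frac14+\frac16+\frac12+\frac2{48}=\frac{23}{24}$ and $\frac16+\frac23+\frac1{48}<\frac{23}{24}$, H\"older's inequality completes the proof.
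\end{proof}

\subsection{The first moment and the terms with two large primes}\label{s43}

Fix a real smooth function $\phi$ which equals $1$ near $0$ and vanishes for $u\ge1$. Let $0\le\phi_1\le1$ be smooth and supported in $[0,\frac1{64}]$, with $\int\phi_1\ge0.99/64$. Put
\[
M=[L^{-1};\phi(u/\epsilon)],\qquad P=[L;\phi_1],\qquad\Omega=PM^2,\qquad\varkappa=\frac1{4\epsilon}\int_0^1\phi'(u)^2du .
\]

\begin{lemma}\label{model}
If the lengths of $[L;V]$ and $[L;V']$ have sum at most $0.666$, then
\[
\E^*\bigl[M^2[L;V][L;V']\bigr]=\varkappa\int_0^\infty VV'\,du+O(\|V\|\|V'\|).
\]
Let $0\le V_3\le1$ be fixed and supported in $u\le\frac5{16}+\delta$, and put $\mathcal G(\tau)=[g;V_3e^{i\tau u}]\,[\cE g;V_3e^{i\tau u}]$. Then
\[
\|\Omega\,\mathcal G(\tau)\|_1\le0.1331\,\varkappa/8+O(\varkappa^{1/2}(1+|\tau|)^C).
\]
For large $X$, the implied constants depend on neither $\epsilon$ nor $z$.
\end{lemma}

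\begin{proof}
Consider a product of our sums of total length at most $0.6661$, and write $n=rn_0$ as before. The $r$-part of a term has period $\rad(r)\le\sqrt r$. So Lemma \ref{bilinear}(1) disposes of the terms with $n_0>1$. Up to an error $O(X^{-\eta})$, we may therefore compute $\E^*$ in the model in which the pairs $(a,b)\bmod p$, for $p>z$, are uniform and independent. In this model $\lambda(p)$ has mean $0$ and variance $1-1/p$.

Write the four weights as inverse Laplace transforms, with $\Re\zeta_1=\Re\zeta_2=1$ for $V,V'$ and $\Re\zeta_3=\Re\zeta_4=1/\epsilon$ for $M^2$. Put $x_i=e^{-\zeta_i\ell(p)}$. The mean of the Euler factor at $p$ is
\[
1+\frac{x_1x_2+x_3x_4+x_3^2+x_4^2-(x_1+x_2)(x_3+x_4)}p+O\Bigl(\frac{\min(1,|\zeta|\ell(p))}{p^{3/2}}\Bigr).
\]
The product over $p$ is $O(|\zeta|^C)$. By Mertens' theorem and Frullani's integral, it tends to
\[
\frac{(\zeta_1+\zeta_3)(\zeta_1+\zeta_4)(\zeta_2+\zeta_3)(\zeta_2+\zeta_4)}{4\zeta_3\zeta_4(\zeta_1+\zeta_2)(\zeta_3+\zeta_4)}
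=\frac1{\zeta_1+\zeta_2}\cdot\frac{\zeta_3\zeta_4}{4(\zeta_3+\zeta_4)}+O\bigl(|\epsilon^2\zeta_1\zeta_2\zeta_3\zeta_4|^C\bigr).
\]
Inverting the transforms gives the first formula.

By Cauchy's inequality, $\|\Omega\mathcal G\|_1\le\|PM[g;\cdot\,]\|_2\,\|M[\cE g;\cdot\,]\|_2$. Both squares have length less than $0.66$, so we may use the model. Each term of either sum contains exactly one prime $p>X^{3/16}$, and its cofactor is less than $X^{3/16}$. Apply the first formula to the cofactors. Up to $O((1+|\tau|)^C)$, the squares of the two norms are at most
\[
\frac\varkappa{64}\int_{3/16}^{5/16+\delta}\frac{du}u\le0.5109\,\frac\varkappa{64},\qquad
\varkappa\int_{3/16}^{5/16+\delta}\Bigl(\frac5{16}+\delta-u\Bigr)\frac{du}u\le0.03465\,\varkappa .
\]
The second formula follows.
\end{proof}

The series $L(s)$ is $L(E,s+\frac12)$ without the Euler factors $L_p(s)$ at the primes $p\le z$ and at the primes where the equation is not minimal. Put $\cL(\zeta)=L(\frac12+s)$ with $s=\zeta/\log X$. This function is entire, and
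\begin{equation}\label{FE}
\cL(\zeta)=w(E)e^{-\zeta}\gamma(\zeta)\cL(-\zeta),\qquad
\gamma(\zeta)=\Bigl(\frac{4\pi^2X}{N_E}\Bigr)^s\frac{\Gamma(1-s)}{\Gamma(1+s)}\prod_{p\text{ omitted}}\frac{L_p(\frac12-s)}{L_p(\frac12+s)} .
\end{equation}
The function $\gamma$ is holomorphic for $\Re\zeta\le0$. It has modulus $1$ on $\Re\zeta=0$, and it is $\ll|\zeta|$ on $\Re\zeta=-1$. It is $\lesssim(1+|s|)^{2\sigma}$ on any fixed line $\Re s=-\sigma<0$, because $N_E\prod_{p\text{ omitted}}p^2\ll X$. If $N_E\ge X/\log X$, then for $\Re\zeta=-1$ or $|\zeta|\le1$,
\begin{equation}\label{gamma}
\gamma(\zeta)=1+O\bigl((1+|\zeta|)^2\log\log X/\log X\bigr).
\end{equation}

Let $V=V_1+V_2$ be real and smooth, with $V_1$ supported in $u\le\frac12+\frac\delta2$ and $V_2$ supported in $[\frac12-\frac\delta2,0.65]$. Let $V_1^*$ be real, smooth, compactly supported and equal to $V_1$ for $u\ge\frac38$. We normalize Fourier transforms by $V_2(u)=\int\hat V_2(\tau)e^{-i\tau u}d\tau$. Let $0\le V_0\le1$ be smooth, equal to $1$ for $u\le\frac12+\frac23\delta$ and to $0$ for $u\ge\frac12+\frac34\delta$. Take $V_3(u)=V_0(u+\frac3{16})$, and put $\mathcal B(\tau)=[L^\flat;V_0e^{i\tau u}]$.

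By \eqref{FE},
\[
[L;V_2]=w(E)\int\hat V_2(\tau)e^{-i\tau}\gamma(i\tau)\cL(-i\tau)\,d\tau .
\]
By \eqref{identity}, the coefficients of $\cL(-i\tau)$ and $\mathcal B(\tau)+\mathcal G(\tau)$ agree up to $X^{1/2+2\delta/3}$. Moving the contour far to the left shows that we may replace the first by the second. Hence, for every curve,
\begin{equation}\label{pointwise}
|[L;V]|\le|[L^\flat;V_1]|+\int|\hat V_2|\,|\mathcal B|\,d\tau+\int\bigl(|\hat V_1^*|+|\hat V_2|\bigr)|\mathcal G|\,d\tau .
\end{equation}

We now choose $V$. Let $\cP(u)=(1-u)^m-u^m$, and put
\[
\mu=\max_{0.359\le u\le0.641}|\cP'(u)|=m(0.641^{m-1}+0.359^{m-1}).
\]
Then $\mu\le2.07\,\cP(\frac1{64})$. For $m=1,2$ this reads $2\le2.07\cdot\frac{31}{32}$. For $m\ge3$ we have $\mu\le1.62\cdot0.86^{m-3}$ and $\cP(\frac1{64})\ge0.95\cdot0.98^{m-3}$.

Let $f_1$ equal $\cP$ on $[\frac38,\frac12]$, be symmetric about $\frac38$, and vanish outside $[\frac14,\frac12]$. Let $f_2$ equal $\cP$ on $[\frac12,0.641]$, decay linearly to $0$ on $[0.641,0.65]$, and vanish elsewhere. Both are continuous, since $\cP(\frac12)=0$. Cauchy's inequality and Plancherel's formula give $\int|\hat f|\le(\int f^2\int f'^2)^{1/4}$. Therefore
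\[
\int|\hat f_1|\le\frac\mu{3072^{1/4}}<0.1344\,\mu,\qquad
\int|\hat f_2|\le0.141\mu\Bigl(0.05\Bigl(\frac1{0.141}+\frac1{0.009}\Bigr)\Bigr)^{1/4}<0.22\,\mu .
\]
Smooth the corners, approximating in the Sobolev norm $H^1$. We obtain $V_1,V_1^*,V_2$ as above, with $V=\cP$ for $u\le0.641$ and $\int(|\hat V_1^*|+|\hat V_2|)\le0.355\,\mu$.

Put $Z=[L;V]$ and $\mathfrak m=\varkappa\,\cP(\frac1{64})/64$. Note that $\cP$ is decreasing on $[0,1]$, that $0.65+\frac1{64}<0.666$, and that
\[
0.355\cdot2.07\cdot0.1331\cdot8<0.79 .
\]
By Lemma \ref{model}, Proposition \ref{UI} and \eqref{pointwise}, we can fix $\epsilon$, independently of $z$, so that $\mathfrak m\ge100$ and, for large $X$,
\begin{equation}\label{key}
\E^*[\Omega Z]\ge0.9\,\mathfrak m,\qquad\E^*[\one_{\mathcal S}|\Omega Z|]\le0.8\,\mathfrak m+O\bigl((\E^*\one_{\mathcal S})^{1/24}\bigr)\quad\text{for every set }\mathcal S.
\end{equation}

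\subsection{Completion of the proofs}\label{s44}

Let $\tilde V(\zeta)$ be the meromorphic continuation of $\int_{\BR}V(u)e^{\zeta u}du$ from $\Re\zeta>0$. Let $V_4$ be smooth, equal to $1$ for $u\le0.3595$ and to $0$ for $u\ge0.36$. Move the contour past $\zeta=0$, apply \eqref{FE}, and truncate as before. This gives
\begin{equation}\label{AFE}
Z=\cP(-\partial)\cL(0)+\frac{w(E)}{2\pi i}\int_{(-1)}\tilde V(\zeta)e^{-\zeta}\gamma(\zeta)[L;V_4e^{\zeta u}]\,d\zeta .
\end{equation}
The same formula holds for any polynomial $\cP$ and any smooth $V$ which equals $\cP$ for $u\le0.641$ and vanishes for $u\ge0.65$.

\begin{lemma}\label{typical}
Let $y=X^{1/(\log\log X)^3}$ and $\Pi=L_y(\frac12)$. Then $\E^*|\log\Pi+\frac12\log\log X|^2\ll\log\log X$. Outside a set of measure $o(1)$,
\begin{equation}\label{as}
|\Omega|\le\Pi^{-1}(\log\log X)^C,\qquad|\cL^{(j)}(0)|\le\Pi\,(\log\log X)^C\quad(0\le j\le m).
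\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\log\Pi=\sum_{z<p\le y}\Bigl(\frac{\lambda(p)}{\sqrt p}+\frac{\lambda(p)^2-2\cdot\one_{p\nmid\Delta}}{2p}\Bigr)+O(1),
\]
and the first claim follows by periodicity.

Put $Y_\pm=[L_y^{\pm1};\phi(u/\delta)]$ and $k=\lfloor(\log\log X)^2\rfloor$. By \eqref{sieve} and Rankin's trick, the terms of $Y_\pm$ with more than $k$ prime factors have $L^2$-norm $\ll(6/5)^{-k}(\log X)^C$. The other terms have weight $1$. They form the Taylor polynomial of degree $k$, evaluated at $x=1$, of
\[
\prod_{z<p\le y}\bigl(1-x\lambda(p)p^{-1/2}+x^2\one_{p\nmid\Delta}/p\bigr)^{\mp1}.
\]
For almost all curves this product is at most $(\log X)^C$ on $|x|=2$. So $Y_\pm=(1+o(1))\Pi^{\pm1}$ for almost all curves.

The sum $\Omega Y_+$ is balanced, so Lemma \ref{balanced}(1) gives the first bound in \eqref{as}. For the second, put $\Omega'=Y_+Y_-^2$, and use \eqref{AFE} and \eqref{pointwise} with $\cP(u)=u^j$. Up to length $\frac38$ we have $g=L\cE^{-1}-1$ and $\cE g=L-\cE$. So $Y_+Y_-[g;\cdot\,]$ and $Y_-[\cE g;\cdot\,]$ are differences of balanced sums. Lemma \ref{balanced}(1) and Proposition \ref{UI} now give $\|\Omega'\cL^{(j)}(0)\|_1\ll(\log\log X)^C$, and the second bound follows.
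\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If we replace $\gamma$ by $1$, the last term of \eqref{AFE} becomes $w(E)Z^\vee$, where $Z^\vee=[L;(V-\cP)(1-u)]$. The sums $\Omega Z^\vee$ and $\Omega[L;V_4e^{\zeta u}]$ are balanced, of length at most $0.376$. By Lemma \ref{balanced} we have $\|\Omega Z^\vee\|_2\ll1$, and we can fix $z$ so that $|\E^*[w(E)\Omega Z^\vee]|\le1$.

Let $\mathcal F$ be the set on which $N_E\ge X/\log X$ and \eqref{as} holds. It has measure $1-o(1)$. On $\mathcal F$, by \eqref{gamma} and Lemma \ref{balanced}(1), replacing $\gamma$ by $1$ changes $\Omega Z$ by $o(1)$ in $L^2$. Also, by \eqref{FE}, \eqref{gamma} and \eqref{as},
\[
\Omega\,\cP(-\partial)\cL(0)=\Omega\bigl((1+\partial)^m-(-\partial)^m\bigr)\cL(0)=(-1)^m(w(E)-1)\,\Omega\,\cL^{(m)}(0)+o(1).
\]

Let $\mathcal A\subset\mathcal F$ be the set on which $w(E)=-1$ and $|\Omega\cL^{(m)}(0)|\ge1$. Let $\mathcal S$ be the union of $\mathcal A$ and the complement of $\mathcal F$, and let $\alpha$ be its measure. Outside $\mathcal S$ the last display is at most $3$ in absolute value. Hence
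\[
\E^*[(1-\one_{\mathcal S})\Omega Z]\le5+O(\alpha^{1/2}).
\]
By \eqref{key}, we get $0.9\,\mathfrak m\le0.8\,\mathfrak m+5+O(\alpha^{1/24})$. Since $\mathfrak m\ge100$, it follows that $\alpha\gg1$. So $\mathcal A$ has measure $\gg1$.

On $\mathcal A$, \eqref{as} gives $|\cL^{(m)}(0)|=\Pi\,(\log\log X)^{O(1)}$. Let $T$ be a large constant. Remove from $\mathcal A$ the pairs with $|\log\Pi+\frac12\log\log X|>T\sqrt{\log\log X}$, and those with $u^4\mid a$, $u^6\mid b$ for some $u>T$. By Lemma \ref{typical}, the rest still has measure $\gg1$. It contains $\gg X^{5/6}$ non-isomorphic curves, all of height $\asymp X$.

For these curves the omitted Euler factors belong to bounded primes. By Leibniz's rule and \eqref{as}, $|c_m(E)|\asymp(\log X)^m|\cL^{(m)}(0)|$. The theorem follows on replacing $X$ by a constant multiple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take the curves just constructed, for $m=1$ and all large $X$. They have $w(E)=-1$ and $L'(E,1)=X^{o(1)}$, so their analytic rank is one. The points $(a/A,b/B)$ lie in a compact set on which $\Delta\ne0$, and the N\'eron differential is a bounded multiple of $dx/2y$. Hence $\Omega_E\asymp X^{-1/12}$. The Tamagawa product is $X^{o(1)}$ by the divisor bound, and the torsion is bounded. The result follows from the definition of $\Sha_{\rm an}(E)$.
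\end{proof}

\end{document}
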